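\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\sO}{\mathscr O}
\newcommand{\sX}{\mathscr X}
\newcommand{\sM}{\mathscr M}
\newcommand{\sD}{\mathscr D}
\newcommand{\sL}{\mathscr L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
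\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Crystalline periods and critical $p$-adic $L$-functions]{Crystalline periods and critical $p$-adic $L$-functions for Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the Hecke eigenspace of a $p$-refined Hilbert cusp form in overconvergent cohomology in terms of the crystalline Frobenius. Its dimension is $\prod([F_v:\Q_p]+1)$, the product being over the places where Frobenius is scalar, so multiplicity one can fail. The $p$-adic $L$-function becomes a homogeneous polynomial in a Frobenius eigenvector, as Perrin-Riou's formalism predicts. It is normalized exactly, even at critical refinements. There it has zeros outside the critical range and satisfies a leading term formula that recovers the complex $L$-values. An appendix proves that the adjoint Selmer group of every cohomological CM Hilbert modular form vanishes.
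\end{abstract}

\maketitle

\section{Introduction}

This article concerns the $p$-adic $L$-functions of cohomological Hilbert cusp forms at critical refinements. Bergdall and Hansen \cite{BH} constructed such functions under a hypothesis called decency. At a critical refinement their function is determined only up to a $p$-adic scalar, and its interpolation formula says nothing about complex $L$-values. We remove both shortcomings by letting the function depend on an \emph{eigenvector} of the crystalline Frobenius, in place of an eigenvalue. In general this change is unavoidable, because the Hecke eigenvalues need not single out a line in overconvergent cohomology.

\subsection{The main result}
Let $F$ be totally real of degree $d$ and let $p$ be any prime. We identify $\mathbf C$ with $\overline{\Q}_p$. This partitions the set $\Sigma$ of embeddings of $F$ into subsets $\Sigma_v$, for $v\mid p$, of size $n_v=[F_v:\Q_p]$. Let $\Gamma_F$ be the Galois group of the largest abelian extension of $F$ unramified outside $p\infty$, and $\sX$ its space of $p$-adic characters. Everything is defined over a sufficiently large finite extension $L/\Q_p$.

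Let $\pi$ be a cohomological cuspidal automorphic representation of $\GL_2(\mathbf A_F)$, of weight $\lambda=(\kappa,w)$ and prime-to-$p$ conductor $\mathfrak n$, with Galois representation $\rho$. Let $\alpha=(\alpha_v)_{v\mid p}$ be a $p$-refinement in the sense of \cite{BH}. Thus either $\pi_v$ is unramified and its Hecke polynomial has roots $\alpha_v,\beta_v$, or $\pi_v$ is an unramified special representation with $U_v$-eigenvalue $\alpha_v$. In the second case put $\beta_v=0$.

An integer $m$ is \emph{critical} if $|2m-w|\le\kappa_\sigma$ for all $\sigma$. For such $m$ and a finite order character $\theta$ of $\Gamma_F$, let $\Lambda^{\rm alg}(\pi\otimes\theta,m+1)$ be the algebraic special value of \cite[Section 1.1]{BH}. It involves a period $\Omega^\epsilon_\pi$, where $\epsilon\in\{\pm1\}^\Sigma$ is the sign of $\theta\chi_{\rm cycl}^m$. If $\theta_v$ has conductor $\varpi_v^{c_v}$, put\footnote{For the exponent of $\theta(\varpi_v)$ in the first Euler factor we follow \cite[Corollary 7.6.7]{BH}.}
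\[
\Lambda_\alpha(\theta,m)=\prod_{c_v>0}\Bigl(\frac{q_v^{m+1}}{\alpha_v}\Bigr)^{c_v}\prod_{c_v=0}\Bigl(1-\frac{q_v^m}{\theta(\varpi_v)\alpha_v}\Bigr)\Bigl(1-\frac{\theta(\varpi_v)\beta_v}{q_v^{m+1}}\Bigr)\cdot\Lambda^{\rm alg}(\pi\otimes\theta,m+1).
\]

Let $F_v^{\rm nr}\subset F_v$ be the maximal unramified subfield, of degree $f_v$. Fix $\tilde\alpha_v\in F_v^{\rm nr}\otimes L$ of norm $\alpha_v$, and set
\[
E_v=\{\eta_v\in D_{\rm crys}(\rho_v):\varphi(\eta_v)=\tilde\alpha_v\eta_v\},\qquad E=\prod_{v\mid p}E_v .
\]
The space $E_v$ is an $L$-form of the $\alpha_v$-eigenspace of $\varphi^{f_v}$, so its dimension is $1$ or $2$.

\begin{defn}
A place $v\mid p$ is \emph{irregular} if $\alpha_v=\beta_v$. It is \emph{scalar} if $\dim E_v=2$.
\end{defn}

A scalar place is irregular. It also has $n_v\ge2$, since otherwise the Hodge line would be $\varphi$-stable and would violate weak admissibility.

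For $\sigma\in\Sigma_v$ let $D_\sigma$ be the $\sigma$-component of $D_{\rm dR}(\rho_v)$. This plane contains $E_v$ and the Hodge line $\Fil_\sigma$. Choose a linear form $\delta_\sigma$ on $D_\sigma$ with kernel $\Fil_\sigma$, and put
\[
\delta(\eta)=\prod_{v\mid p}\prod_{\sigma\in\Sigma_v}\delta_\sigma(\eta_v)\qquad(\eta\in E).
\]
Finally, let $\mathscr E$ be the part of the eigenvariety of tame level $\mathfrak n$ on which the central weight $w$ is fixed, and let $x\in\mathscr E$ be the point of $(\pi,\alpha)$.

\begin{thm}[Section \ref{sec:L}]\label{thm:main}
For every $(\pi,\alpha)$ and every sign $\epsilon$ there is a map $\eta\mapsto L_p^\epsilon(\pi,\eta)$ from $E$ to $\sO(\sX)$. It is a polynomial, homogeneous of degree $n_v$ in $\eta_v$, with the following properties.

\smallskip\noindent\textbf{\emph{a. Canonicity:}} The map is determined, with no further ambiguity, by $\Omega_\pi^\epsilon$ and the $\delta_\sigma$. Scaling $1/\Omega_\pi^\epsilon$ or one $\delta_\sigma$ scales it by the same constant. If $\alpha$ is decent and all $\eta_v\ne0$, then $L_p^\epsilon(\pi,\eta)$ is a non-zero constant times the function of \cite{BH}. The constant is $\delta(\eta)$ if $\alpha$ is non-critical.

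\smallskip\noindent\textbf{\emph{b. Support:}} $L_p^\epsilon(\pi,\eta)$ is supported on characters of sign $\epsilon$.

\smallskip\noindent\textbf{\emph{c. Growth:}} It has order at most $h=\sum_{v\mid p}\operatorname{ord}_v(p)v_p(\alpha_v)+\sum_\sigma(\kappa_\sigma-w)/2$.

\smallskip\noindent\textbf{\emph{d. Interpolation:}} Let $m\in\Z$ and let $\chi=\theta\chi_{\rm cycl}^m$ have sign $\epsilon$.
\begin{enumerate}
\item[(i)] If $m$ is critical, then $L_p^\epsilon(\pi,\eta)(\chi)=\delta(\eta)\Lambda_\alpha(\theta,m)$.
\item[(ii)] If $\eta_v\in\Fil_\sigma$ for one $\sigma\in\Sigma_v$ with $|2m-w|\le\kappa_\sigma$, then $L_p^\epsilon(\pi,\eta)(\chi)=0$, whether or not $m$ is critical.
\end{enumerate}

\smallskip\noindent\textbf{\emph{e. Variation:}} A small neighborhood $U\subset\mathscr E$ of $x$ has a blow-up $\widetilde U$ whose reduced fiber over $x$ is $\prod_v\mathbf P(E_v)$. There are sections $\boldsymbol\delta$ over $\widetilde U$ and $\mathbf L$ over $\widetilde U\times\sX$ of the line bundle $\sO(1)$ such that:
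\begin{enumerate}
\item[(i)] On the fiber over $x$ they are $\delta(\eta)$ and $L_p^\epsilon(\pi,\eta)$.
\item[(ii)] Above a decent classical point, $\mathbf L$ is a non-zero constant times the function of \cite{BH}.
\item[(iii)] For $\chi$ as in d(i), the quotient $\mathbf L(\chi)/\boldsymbol\delta$ is an analytic function on $U$, with value $\Lambda_\alpha(\theta,m)$ at $x$.
\end{enumerate}

\smallskip\noindent\textbf{\emph{f. Uniqueness:}} Assume Leopoldt's conjecture for $(F,p)$, and that some $\Lambda_\alpha(\theta,m)$ of sign $\epsilon$ is non-zero. Let $\mathbf L'$ be a section satisfying e(iii), whose specializations at non-critical classical points satisfy b, c and d(i) up to scalars. Then $\mathbf L'$ equals $L_p^\epsilon(\pi,\eta)$ on the fiber over $x$.
\end{thm}

Suppose that $\alpha$ is decent and critical, so that \cite[Theorem 1.1.2]{BH} applies. Then $\widetilde U=U$ and $\boldsymbol\delta(x)=0$. In this case the exact normalization in a and f, the zeros in d(ii) at non-critical $m$, and the leading term formula e(iii) go beyond that theorem.

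\subsection{Hecke eigenclasses}
Let $Y$ be the Hilbert modular variety of level $K_1(\mathfrak n)$ away from $p$ and Iwahori level at $p$. It carries an algebraic local system $\sL_\lambda$ and a local system of distributions $\sD_\lambda$, related by the integration map $I_\lambda$. Let $\fm$ be the maximal ideal of the Hecke algebra attached to $(\pi,\alpha)$. The refinement is called \emph{non-critical} if $I_\lambda$ induces an isomorphism on cohomology localized at $\fm$. The refined eigenform, divided by $\Omega_\pi^\epsilon$, gives a class $\Phi\in H^d_c(Y,\sL_\lambda)^\epsilon[\fm]$.

\begin{thm}[Section \ref{subsec:eigenclasses}]\label{thm:eigen}
The cohomology $H^*_c(Y,\sD_\lambda)_\fm$ is concentrated in degree $d$, and there is a canonical isomorphism
\[
\bigotimes_{v\mid p}\Sym^{n_v}E_v\ \simeq\ H^d_c(Y,\sD_\lambda)^\epsilon[\fm],\qquad \otimes_v\,\eta_v^{n_v}\mapsto\Psi_\eta ,
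\]
such that $I_\lambda(\Psi_\eta)=\delta(\eta)\Phi$. The eigenvariety is Cohen--Macaulay at $x$, of type $\prod_{v\text{ scalar}}(n_v+1)$. The refinement is non-critical if and only if no place is scalar and $\delta\ne0$.
\end{thm}

Scalar places occur for very simple forms. If an elliptic curve over $\Q$ has good reduction at $p$ and $a_p=0$, then $\varphi^2=-p$.

\begin{cor}
Let $\pi$ be the base change of such a curve to a real quadratic field in which $p$ is inert. Then its unique refinement is critical, each $H^2_c(Y,\sD_\lambda)^\epsilon[\fm]$ has dimension $3$, and the eigenvariety is not Gorenstein at $x$.
\end{cor}

This settles two questions raised in \cite[Sections 1.6 and 1.7]{BH}: these examples are all critical, and the smoothness theorem of \cite{BH} fails without the condition $\alpha_v\ne\beta_v$. So does its multiplicity one theorem. Moreover, although $\alpha$ is critical here, $\delta(\eta)\ne0$ for all $\eta$ outside two lines.

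Theorem \ref{thm:eigen} rests on the next result, which is due to Newton and Thorne \cite{NT} unless $\pi$ has complex multiplication by a subfield of $F(\zeta_{p^\infty})$.

\begin{thm}[Appendix \ref{app}]\label{thm:selmer}
For every cohomological cuspidal $\pi$ and every $p$, one has $H^1_f(F,\ad\rho)=0$.
\end{thm}

\subsection{The method}
Near $x$, each $\sigma$ gives a weight coordinate $k_\sigma$ and an ideal $\fd_\sigma\ni k_\sigma$. This ideal cuts out the locus where the $\sigma$-weight is constant and the Galois representation is de Rham at $\sigma$. Let $\sM$ be the module of overconvergent cohomology. Using a pairing, we construct a functional $\phi$ on $\sM$ that factors through classical cohomology at all cohomological weights. This property forces $a\phi/\prod k_\sigma$ to be regular for $a\in\prod\fd_\sigma$.

The main step shows that all functionals on $\sM$ arise in this way. We present the local ring at $x$ as a quotient of a determinantal ring whose canonical module is $\prod\fd_\sigma$, and then use that a canonical module has only scalar endomorphisms. There is no patching, and hence no condition on the residual representation.

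\subsection{Comparison with earlier work}
The closest earlier result is \cite{BH}. We use its period maps and its basic results on the eigenvariety throughout. That article extends Bella\"iche's work over $\Q$ \cite{Bel}, where secondary $p$-adic $L$-functions play a role similar to e(iii). Non-critical refinements are also treated in \cite{BDJ}. The shape of d(i) comes from Perrin-Riou's conjectures \cite{PR}. Over $\Q$, Kato's Euler system \cite{Kato} gives a function of that shape, which is studied at critical points in \cite{BB}.

Betina and Williams \cite{BW} showed that the eigencurve is Gorenstein at irregular points of weight at least two. Such points are never scalar. For the eigencurve at weight one points with scalar Frobenius, see \cite{BMP}. Our operators $N_\sigma$ are those of the local model of Breuil, Hellmann and Schraen \cite{BHS}, which requires distinct Frobenius eigenvalues. Unexpected multiplicities in rank three were found by patching in \cite{HHS}. The pairing that we use goes back to W.~Kim and Bella\"iche, and was studied for Hilbert modular forms in \cite{BBL}. The commutative algebra is in the spirit of the criteria of Wiles, Lenstra and Diamond; compare \cite{BIK}.

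Concentration in degree $d$ was conjectured in \cite{BH}, and deduced there from Caraiani--Tamiozzo \cite{CT} under a residual hypothesis. Pan \cite{Pan} has related bounds for completed cohomology. Our proof uses the partial Frobenius on supersingular strata, as in \cite{Nek,TX}. The recent results on adjoint Selmer groups in \cite{AHTW,KP} go in other directions than Theorem \ref{thm:selmer}. Our proof of it follows the Euler system argument of Flach \cite{Fl}, with classes made by level raising as in \cite{Rib,BD}. The control of denominators and the use of Liu's theorem are modeled on \cite{NT}.

Two problems remain. We do not show that $L_p^\epsilon(\pi,\eta)$ is non-zero when $\delta(\eta)=0$. Also, Perrin-Riou predicts a linear form on all of $\bigwedge^d\bigl(\bigoplus_\sigma D_\sigma\bigr)$, and we construct it only on the span of the vectors coming from refinements.

\subsection{Organization and notation}
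Section \ref{sec:vanishing} treats cohomology outside degree $d$. Section \ref{sec:eigen} determines the eigenvariety at $x$, and Section \ref{sec:L} proves Theorems \ref{thm:eigen} and \ref{thm:main}. The appendix is independent of these sections.

We keep the normalizations of \cite{BH}. In particular, Frobenius elements are geometric and the cyclotomic character has Hodge--Tate weight $-1$. The operator $U_v$ is normalized as on $\sD_\lambda$, so its eigenvalue is $\alpha_v^\sharp=\varpi_v^{(\kappa-w)/2}\alpha_v$. When $\sigma$ is given, $v$ denotes the place with $\sigma\in\Sigma_v$.

For a place $v$ prime to $p$ and the level, we put
\[
t_v=T_v^2-(q_v+1)^2S_v .
\]
Its eigenvalue on $\pi$ is non-zero, because $\pi_v$ is generic. Replacing $T_v,S_v$ by their transposes $S_v^{-1}T_v,S_v^{-1}$ changes $t_v$ by a unit.

\section{Cohomology outside the middle degree}\label{sec:vanishing}

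\subsection{Finite coefficients}
Let $K=K^pK_p$ be a level with $K^p$ sufficiently small. In particular, we ask that $K\cap F^\times$ consist of totally positive units. Let $N$ be a $\Z_p$-module of finite cardinality, with a continuous action of $K_p$ that is trivial on $K\cap F^\times$.

\begin{prop}\label{prop:kill}
Let $\ell$ be a prime that splits completely in $F$ and is prime to $2p$ and the level. Then $t_\ell=\prod_{v\mid\ell}t_v$ kills $H^i(Y_K,N)$ for $i<d$, and $H^i_c(Y_K,N)$ for $i>d$.
\end{prop}

\begin{proof}
The two statements are Poincar\'e dual, so we prove the first. We use the smooth model of $Y_K$ over $\Z_{(\ell)}$, with its compactifications and Iwahori covers; see \cite{Dia}. The sheaf $N$ extends to this model, and its cohomology can be computed on the geometric special fiber $\overline Y$ \cite{LS}.

For $v\mid\ell$ let $Z_v\subset\overline Y$ be the locus where the $v$-divisible group of the abelian variety is supersingular, and put $Z=\bigcup Z_v$. Then $Z$ is proper. Its complement in the minimal compactification $j:\overline Y\to\overline Y{}^*$ is affine, being the non-vanishing locus of the Hasse invariant. The kernel of $H^i(\overline Y,N)\to H^i(Z,N)$ is a quotient of $H^i_c(\overline Y{}^*-Z,Rj_*N)$. This group is dual to $H^{2d-i}(\overline Y{}^*-Z,j_!N^\vee)$, so it is zero for $i<d$ by Artin vanishing. It remains to show that $t_\ell$ kills $H^*(Z,N)$.

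The two projections $p_1,p_2$ of the correspondence $T_v$ are finite flat of degree $\ell+1$, and $p_1^{-1}Z_{v'}=p_2^{-1}Z_{v'}$ as sets for each $v'$. The trace of a finite flat map commutes with base change. So $T_v$ and $S_v$ act on the compactly supported cohomology of the locally closed sets defined by the $Z_{v'}$, compatibly with excision.

Let $W\subset Z_v$ be such a set. At a geometric point $A$ of $W$, the group $A[v]$ has a unique subgroup of order $\ell$. Thus $p_1$ and $p_2$ are universal homeomorphisms over $W$, and $T_v=(\ell+1)(p_1^*)^{-1}p_2^*$. Dividing twice by the unique subgroup replaces $A$ by $A/A[v]$. Hence $T_v^2=(\ell+1)^2S_v$ on $H^*_c(W,N)$. Filtering $Z$ by the closed sets $Z_{v_1}\cup\dots\cup Z_{v_r}$ finishes the proof.
\end{proof}

\begin{lem}\label{lem:boundary}
There is a modulus $\mathfrak f$ with the following property. If a prime $v$ is generated by a totally positive $\xi\equiv1\bmod\mathfrak f$, then $(T_v-2)^{d+1}$ kills the cohomology $H^*(\partial Y_K,N)$ of the Borel--Serre boundary.
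\end{lem}

\begin{proof}
Let $B$ be the upper triangular Borel subgroup. The components of $\partial Y_K$ are classifying spaces of the groups $\Gamma_g=(B(F)^+\cap gKg^{-1})/(K\cap F^\times)$, for finitely many $g$. Let $\mathfrak a_g\simeq\Z^d$ be the unipotent subgroup of $\Gamma_g$. The groups $H^*(\mathfrak a_g,N)=H^*(\mathfrak a_g\otimes\Z_p,N)$ are finite. So we may take $\mathfrak f$ divisible enough that the following hold:
\begin{itemize}
\item $K$ is maximal and each $g$ is trivial away from $\mathfrak f$;
\item $\diag(\xi,1)$ and $\diag(1,\xi)$ lie in $gKg^{-1}$ away from $v$, and they act trivially on $N$ and on $H^*(\mathfrak a_g,N)$;
\item $q_v-1$ kills $N$.
\end{itemize}
Conjugation by $\diag(\xi,1)$ is an injection $\gamma:\Gamma_g\to\Gamma_g$ of index $q_v$. The group $\Gamma_g$ has two orbits on $\mathbf P^1(\mathcal O_F/v)$, and accordingly $T_v=\gamma^*+\gamma_*$ on $H^*(\Gamma_g,N)$.

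Now $\gamma^*$ acts trivially on each $H^i(\Gamma_g/\mathfrak a_g,H^j(\mathfrak a_g,N))$, so $(\gamma^*-1)^{d+1}=0$. Since $\gamma_*\gamma^*=q_v=1$, we have $T_v-2=\gamma_*(\gamma^*-1)^2$.
\end{proof}

\subsection{Distribution coefficients}

\begin{thm}\label{thm:vanishing}
The group $H^i_c(Y,\sD_\lambda)_\fm$ is zero for $i\ne d$, and the map $I_\lambda:H^d_c(Y,\sD_\lambda)_\fm\to H^d_c(Y,\sL_\lambda)_\fm$ is surjective.
\end{thm}

\begin{proof}
We may replace $\sD_\lambda$ by the Banach module $\mathbf D$ of distributions of a fixed radius, because the finite slope cohomology is the same. Its unit ball $\mathbf D^\circ$ is the dual of a lattice $\mathbf A^\circ$ of functions. So $\mathbf D^\circ$ is an inverse limit of finite modules $N$ as above, and so is its intersection with the kernel of $\mathbf D\to\sL_\lambda$.

The cohomology of $Y$ is a direct summand of that of a cover $Y_K$ with $K^p$ small. On $Y_K$, cohomology commutes with these inverse limits, so Proposition \ref{prop:kill} applies to both modules. Since $t_\ell\notin\fm$, we obtain the vanishing for $i>d$ and the surjectivity.

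Suppose that $i<d$ and that $\Psi\ne0$ is an eigenclass in degree $i$. After applying $t_\ell$ and scaling, we may assume that $\Psi$ comes from $H^{i-1}(\partial Y_K,\mathbf D^\circ)$. By duality in finite slope \cite[Proposition 6.2.2]{BH}, there is $z\in H_i^{\rm BM}(Y_K,\mathbf A^\circ)$ with $\langle\Psi,z\rangle\ne0$. Modulo $p^n$, pairing with $z$ factors through the cohomology of a finite quotient $N$ of $\mathbf D^\circ$.

As $\rho$ is absolutely irreducible, some $\tau$ in the commutator subgroup of $G_F$ has $\tr\rho(\tau)\ne2$. By Chebotarev's theorem there is a prime $v$ as in Lemma \ref{lem:boundary} whose $T_v$-eigenvalue is congruent to $\tr\rho(\tau)$ modulo $p^n$. Hence $p^n$ divides $(\tr\rho(\tau)-2)^{d+1}\langle\Psi,z\rangle$. This is false for large $n$.
\end{proof}

\section{The eigenvariety}\label{sec:eigen}

\subsection{A neighborhood of a classical point}\label{subsec:nbhd}
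A $p$-adic weight is a pair $(\lambda_1',\lambda_2')$ of characters of $\mathcal O_p^\times$. The space $\mathscr E$ lies over the weights with $\lambda_1'\lambda_2'=\lambda_1\lambda_2$. Write $\kappa_\sigma+k_\sigma$ for the derivative of $\lambda_1'/\lambda_2'$ in the direction $\sigma$. The $k_\sigma$ are local coordinates at $\lambda$, and we put $k=\prod_\sigma k_\sigma$.

By Theorem \ref{thm:vanishing}, the point $x$ lies on the middle-degree eigenvariety of \cite{BH}. Twisting by characters of $\Gamma_F$ identifies that space, near $x$, with the product of $\mathscr E$ and a neighborhood of $1$ in $\sX$. So \cite[Sections 6.4 and 6.5]{BH} give the following.

There are arbitrarily small affinoid neighborhoods $U\subset\mathscr E$ of $x$, finite over a polydisc $\Omega$, with $x$ as their only point over $\lambda$. Each comes with a Hecke-stable direct summand $\sM$ of $H^d_c(Y,\sD_\Omega)^\epsilon$, and the following hold.
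\begin{enumerate}
\item $\sM$ is an $\sO(U)$-module, finite free over $\sO(\Omega)$. Its fiber at $\lambda$ is $H^d_c(Y,\sD_\lambda)^\epsilon_\fm$.
\item $U$ is reduced and equidimensional. The classical points of small slope and tame conductor $\mathfrak n$ are Zariski dense. Consequently $\sM$ has rank one on every component of $U$.
\item $\rho$ deforms to a representation $\rho_U$ over $\sO(U)$ with absolutely irreducible fibers. Its traces and the $U_v$ generate $\sO(U)$ over $\sO(\Omega)$.
\item For $v\mid p$, there is a twist $r_v$ of $\rho_{U,v}$, by a character depending only on the weight, whose $\sigma$-Hodge--Tate--Sen weights are $0$ and $\kappa_\sigma+1+k_\sigma$. At classical points, $U_v$ is an eigenvalue of $\varphi^{f_v}$ on $D^+_{\rm crys}(r_v)$.
\end{enumerate}
We shrink $U$ whenever convenient. The twisting character is crystalline at $x$, and we use it to transport $E_v$, $D_\sigma$ and $\delta_\sigma$ to the fiber of $r_v$.

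Let $\Lambda=L[[k_\sigma]]$, and let $A$ and $M$ be the completions of $\sO(U)$ and $\sM$ at $x$. We also write $\fm$ for the maximal ideal of $x$. Put $s_v=\alpha_v^\sharp/U_v-1$ and
\[
A^\cl=\bigotimes_{v\text{ irregular}}L[s_v]/(s_v^2),\qquad M^\cl=H^d_c(Y,\sL_\lambda)^\epsilon_\fm .
\]
If $\pi_v$ is unramified, its spherical vector generates its Iwahori invariants under $U_v$. It follows that $A$ acts on $M^\cl$ through $A^\cl$, that $M^\cl$ is free of rank one over $A^\cl$, and that $\Phi$ spans its socle.

\subsection{The de Rham ideals}
Let $\mathcal D_v$ be the $(\varphi,\Gamma)$-module of $r_v$ over the relative Robba ring, twisted by the unramified character $\varpi_v\mapsto U_v^{-1}$. Its fiber at $x$ has $H^0=E_v$.

Take the $\sigma$-component of $D^+_{{\rm dif},n}(\mathcal D_v)$, for $n$ large \cite{BC}, and reduce it modulo $t^{\kappa_\sigma+2}$. The result is a finite projective $\sO(U)$-module with an action of $\Gamma$. At $x$, the trivial character of $\Gamma$ occurs in it twice: once in degree $0$ and once in degree $\kappa_\sigma+1$ of the $t$-adic filtration. After shrinking $U$, this generalized eigenspace lifts uniquely to a $\Gamma$-stable direct summand $V_\sigma$.

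The module $V_\sigma$ is free of rank two, with fiber $D_\sigma$ at $x$. Its part in degree $\kappa_\sigma+1$ is a line lifting $\Fil_\sigma$. Choose a generator $h_\sigma$ of this line, and a perfect alternating form $\wedge$ on $V_\sigma$ such that $\delta_\sigma(y)=y\wedge h_\sigma$ at $x$.

Let $\nabla$ be the infinitesimal generator of $\Gamma$, and let $N_\sigma=-\nabla$ on $V_\sigma$. By (4), $N_\sigma$ acts as $k_\sigma$ on $h_\sigma$ and as $0$ on the quotient. Thus there is a linear form $\nu_\sigma$ on $V_\sigma$ with
\[
N_\sigma(y)=\nu_\sigma(y)h_\sigma,\qquad\nu_\sigma(h_\sigma)=k_\sigma .
\]

\begin{defn}
Let $\fd_\sigma=\nu_\sigma(V_\sigma)$ and $\fd=\prod_\sigma\fd_\sigma$. These are ideals of $\sO(U)$.
\end{defn}

\begin{lem}\label{lem:dR}
Let $B$ be an Artinian quotient of $\sO(U)$. If $k_\sigma B=0$ and $r_v\otimes B$ is de Rham, then $\fd_\sigma B=0$. If $B$ is a quotient of $A$ and $\fd_\sigma B=0$ for all $\sigma\in\Sigma_v$, then $r_v\otimes B$ is de Rham.
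\end{lem}

\begin{proof}
In the first case $N_\sigma$ is both semisimple and nilpotent on $V_\sigma\otimes B$. In the second case $\Gamma$ acts trivially on $V_\sigma\otimes B$. These invariants lift to $D^+_{{\rm dif},n}$, because $\nabla$ is invertible in all higher degrees.
\end{proof}

We next produce crystalline periods. By \cite[Theorems 4.4.3 and 4.4.5]{KPX}, the cohomology of $\mathcal D_v$ is computed, compatibly with base change, by a complex $C^0\to C^1\to C^2$ of finite free modules. We may take it to be minimal at $x$, so that $C^0$ has rank $\dim E_v$. By (2) and (4), the map $C^0\to C^1$ has a non-zero kernel at every generic point of $U$. As $U$ is reduced, we conclude:
\begin{equation}\label{eq:period}
H^0(\mathcal D_v)\text{ contains an element with zero annihilator.}
\end{equation}

Suppose that $v$ is not scalar. Then $C^0\to C^1$ is zero, so a generator of $E_v$ lifts to some $\tilde\eta_v\in H^0(\mathcal D_v)$. Its image in $V_\sigma$ is unimodular and is killed by $N_\sigma$. So there are $u_\sigma\in\sO(U)$ with
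\begin{equation}\label{eq:nonscalar}
\nu_\sigma(y)=u_\sigma\cdot(\tilde\eta_v\wedge y),\qquad\fd_\sigma=(u_\sigma),\qquad k_\sigma=u_\sigma\cdot(\tilde\eta_v\wedge h_\sigma).
\end{equation}
At a scalar place we have the following substitute.

\begin{lem}\label{lem:scalar}
Let $v$ be scalar. There are a free $A$-module $W_v$ lifting $E_v$, an endomorphism $X_v$ of $W_v$, and isomorphisms $W_v\simeq V_\sigma\otimes A$ lifting $E_v=D_\sigma$, with the following properties.
\begin{enumerate}
\item Let $Y_v$ be the $(n_v+2)\times2$ matrix whose rows are the $\nu_\sigma$, for $\sigma\in\Sigma_v$, and the rows of $X_v$. Its entries lie in $\fm$, and its $2\times2$ minors vanish.
\item Over an Artinian quotient of $A$ on which $r_v$ is constant, $X_v$ is the scalar $s_v$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal R$ be the Robba ring. For $j\ge1$ the operator $\nabla$ is invertible on $t^{-j}\mathcal R/t^{1-j}\mathcal R$. So if $W$ is a unipotent representation of $G_{F_v}$, the inclusion $D_{\rm rig}(W)\subset t^{-j}D_{\rm rig}(W)$ induces an isomorphism on cohomology. Using $H^0$ and $H^1$, we see that the functor $W\mapsto D_{\rm rig}(W)[1/t]$ is fully faithful on unipotent representations, and that its image is closed under extensions of $(\varphi,\Gamma)$-modules.

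After inverting $t$, the fiber of $\mathcal D_v$ at $x$ is trivial, being spanned by $E_v$. Therefore each Artinian quotient $B$ of $A$ gives a unipotent representation $W_B$ with
\[
(\mathcal D_v\otimes B)[1/t]=D_{\rm rig}(W_B)[1/t].
\]
By functoriality, $W_B$ is a $B$-module.

Taking the $\Gamma$-unipotent part of the $\sigma$-component of $D_{\rm dif}$ is a fiber functor on unipotent representations; it is Fontaine's functor $D_{\rm pdR}$ \cite{Fo}. It sends $W_B$ to $V_\sigma\otimes B$. It is isomorphic to the forgetful functor, since torsors under a pro-unipotent group over $L$ are trivial. Fix such an isomorphism for each $\sigma$. Put $W_v=\varprojlim W_B$, and let $X_v=g-1$ for a Frobenius lift $g$.

If $r_v$ is constant over $B$, then $W_B$ is $E_v\otimes B$ twisted by the unramified character $g\mapsto\alpha_v^\sharp/U_v$. This proves (2). With Lemma \ref{lem:dR}, it also shows that $Y_v$ has entries in $\fm$.

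Finally, $H^0(\mathcal D_v)\otimes A=\varprojlim H^0(\mathcal D_v\otimes B)$ injects into the Galois invariants of $W_v$. These are killed by $X_v$ and by each $\nu_\sigma$. By \eqref{eq:period}, the matrix $Y_v$ kills a vector with zero annihilator, so its minors vanish.
\end{proof}

\begin{prop}\label{prop:classical}
The kernel of $A\to A^\cl$ is $\mathfrak b=\sum_\sigma\fd_\sigma A$.
\end{prop}

\begin{proof}
The weight and $\rho_U$ are constant over $A^\cl$, so the kernel contains $\mathfrak b$ by Lemma \ref{lem:dR}.

Conversely, let $B$ be an Artinian quotient of $A/\mathfrak b$. The weight is constant over $B$, and $\rho_U\otimes B$ is de Rham at $p$. If this deformation were not constant, the subring of $B$ generated by its traces would surject onto the dual numbers. That would give a non-split de Rham extension of $\rho$ by itself. Since every $\pi_v$ is generic, the local conditions $H^1_g$ and $H^1_f$ agree for $\ad\rho$; see \cite[Section 1]{NT}. So no such extension exists, by Theorem \ref{thm:selmer}.

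Thus $B$ is generated by the $U_v$. If $v$ is not scalar, then $\tilde\eta_v$ is a unimodular vector in the constant module $D_{\rm crys}(r_v\otimes B)$, with $\varphi^{f_v}$-eigenvalue $U_v$. Hence $s_v^2=0$ in $B$, and $s_v=0$ unless $v$ is irregular. If $v$ is scalar, then $s_v^2=\det X_v=0$. So $B$ is a quotient of $A^\cl$.
\end{proof}

\subsection{Algebraic functionals}
Write $\sM^\vee=\Hom_{\sO(\Omega)}(\sM,\sO(\Omega))$.

\begin{defn}
An element $\phi\in\sM^\vee$ is \emph{$\sigma$-algebraic} if its specialization factors through $I_{\lambda'}$ at each cohomological weight $\lambda'=(\kappa',w)\in\Omega$ with $\kappa'_\sigma=\kappa_\sigma$ and all other $\kappa'_\tau$ large. It is \emph{algebraic} if this holds for every $\sigma$, and also at $\lambda'=\lambda$. In that case $\phi$ induces a linear form on $M^\cl$, so that $\phi(\Phi)$ is defined.
\end{defn}

\begin{lem}\label{lem:divide}
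If $\phi$ is $\sigma$-algebraic, then $\fd_\sigma\phi\subset k_\sigma\sM^\vee$.
\end{lem}

\begin{proof}
Let $\lambda'$ be as in the definition. The module $I_{\lambda'}(\sM)$ is cuspidal by (3), so the Hecke operators away from $\mathfrak np$ act semisimply on it. Hence $\rho_U$ is locally constant, and so de Rham, over the quotient of $\sO(U)$ that acts faithfully on this module. By Lemma \ref{lem:dR}, the ideal $\fd_\sigma$ kills $I_{\lambda'}(\sM)$. Thus $\fd_\sigma\phi$ vanishes at all these weights, and they are Zariski dense in the hyperplane $k_\sigma=0$.
\end{proof}

\begin{lem}\label{lem:exists}
There is an algebraic $\phi$ with $\phi(\Phi)=1$.
\end{lem}

\begin{proof}
Let $\Omega^*$ be the image of $\Omega$ under $(\lambda'_1,\lambda'_2)\mapsto(1/\lambda'_2,1/\lambda'_1)$. Pair $\sD_\Omega$ with $\sD_{\Omega^*}$ by
\[
[\mu,\mu']=\iint(\lambda_1'/\lambda_2')(1-\varpi_pzz')\,d\mu(z)\,d\mu'(z').
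\]
The matrix $\left(\begin{smallmatrix}0&1\\\varpi_p&0\end{smallmatrix}\right)$ normalizes the Iwahori subgroup. It conjugates $g=\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)$ to $g'=\left(\begin{smallmatrix}e&c/\varpi_p\\\varpi_pb&a\end{smallmatrix}\right)$, and
\[
(cz+e)(\varpi_pbz'+a)\bigl(1-\varpi_p(gz)(g'z')\bigr)=\det(g)(1-\varpi_pzz').
\]
Hence $[g\mu,g'\mu']=[\mu,\mu']$. Translation by this matrix and cup product now give a pairing
\[
H^d_c(Y,\sD_\Omega)\times H^d_c(Y,\sD_{\Omega^*})\to\sO(\Omega).
\]

At a cohomological weight $\lambda'$ the integrand is $\prod_\sigma\sigma(1-\varpi_pzz')^{\kappa'_\sigma}$. So the pairing factors through the two integration maps, and it induces a twist of the Poincar\'e pairing. The latter is perfect on cuspidal cohomology. Thus some class $\Phi'$, in the generalized eigenspace of a refinement of $\pi^\vee$, satisfies $[\Phi,\Phi']=1$. By Theorem \ref{thm:vanishing} and (1), applied to that refinement, $\Phi'$ lifts to a class $\Psi'\in H^d_c(Y,\sD_{\Omega^*})$. Take $\phi=[\,\cdot\,,\Psi']$.
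\end{proof}

Fix such a $\phi$. The $k_\sigma$ are pairwise coprime, so Lemma \ref{lem:divide} gives an $\sO(U)$-linear map
\[
\Theta:\fd\to\sM^\vee,\qquad a\mapsto a\phi/k .
\]

\subsection{The structure theorem}
Let $\Pol$ be the space of polynomials on $E$ that are homogeneous of degree $n_v$ in $\eta_v$ for each $v$.

\begin{thm}\label{thm:structure}
For $U$ small, $\sM$ is free of rank one over $\sO(U)$ and $\Theta$ is an isomorphism. There is an isomorphism $\fd/\fm\fd\simeq\Pol$ that sends $\prod_\sigma\nu_\sigma(y_\sigma)$ to $\prod_\sigma(\eta_v\wedge y_\sigma)$, for all $y_\sigma\in V_\sigma$. In particular it sends $k$ to $\delta$.
\end{thm}

\begin{proof}
We may work over $A$. Let $a$ be the number of scalar places, and $b$ the number of irregular places that are not scalar.

\emph{Step 1: a determinantal ring.} Take the power series ring over $L$ in these variables:
\begin{itemize}
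\item the entries of an $(n_v+2)\times2$ matrix $Y_v$, for each scalar $v$;
\item $u_\sigma$, for each $\sigma$ above a non-scalar place;
\item $s_v$, for each irregular non-scalar $v$;
\item $z_\sigma$, for each $\sigma\in\Sigma$.
\end{itemize}
Let $Q$ be its quotient by the $2\times2$ minors of the $Y_v$. The determinantal ring of $Y_v$ has dimension $n_v+3$. So $\dim Q=d+c$, where $c=d+3a+b$.

We map $Q$ to $A$ as the notation suggests, using bases of the $W_v$ and the following choice of $z_\sigma$. Above a non-scalar place, put $z_\sigma=\tilde\eta_v\wedge h_\sigma-(\tilde\eta_v\wedge h_\sigma)(x)$. Above a scalar place, scale $h_\sigma$ by a unit so that $h_\sigma=\bar h_\sigma+z_\sigma\bar h'_\sigma$, where $\bar h_\sigma,\bar h_\sigma'$ is a basis of $L^2$ and $z_\sigma\in\fm$. The map $Q\to A$ is surjective by Proposition \ref{prop:classical}.

The formulas \eqref{eq:nonscalar} and $k_\sigma=\nu_\sigma(h_\sigma)$ define lifts of the $k_\sigma$ to $Q$, which make $Q$ a $\Lambda$-algebra. Let $\mathfrak D_\sigma\subset Q$ be the ideal generated by $u_\sigma$, or by the row $\nu_\sigma$. It contains $k_\sigma$ and maps onto $\fd_\sigma A$. Put $\mathfrak D=\prod\mathfrak D_\sigma$ and $\mathfrak B=\sum\mathfrak D_\sigma$.

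The determinantal ring of $Y_v$ is a Cohen--Macaulay domain. Its canonical module is the $n_v$-th power of the ideal generated by a row \cite[Section 7.3]{BrH}, and all row ideals are isomorphic as modules. Hence $Q$ is Cohen--Macaulay with canonical module $\mathfrak D$.

Let $\widetilde Z\to\Spec Q$ parametrize a line $[\eta_v]$ in the kernel of each $Y_v$. It is regular, and it is the blow-up of $\mathfrak D$. Locally on $\widetilde Z$, the formulas \eqref{eq:nonscalar} hold for every $\sigma$. At a closed point, the functions $u_\sigma$ and $\eta_v\wedge h_\sigma$, less their values, form part of a regular system of parameters. So the $k_\sigma$ cut out a subset of codimension $d$ in $\widetilde Z$. They therefore form part of a system of parameters of $Q$.

\emph{Step 2: a finite flat cover of $A$.} Let $\mathfrak a=\ker(Q\to A)$. By Proposition \ref{prop:classical}, the image of $\mathfrak a$ in $Q/\mathfrak B$ is the kernel of $Q/\mathfrak B\to A^\cl$. By Lemma \ref{lem:scalar}(2), that kernel is generated by the following $c$ elements:
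\begin{itemize}
\item three for each scalar $v$, expressing that $X_v$ is a scalar;
\item $s_v^2$, for each of the other irregular $v$;
\item one for each $\sigma$, expressing $z_\sigma$ in terms of the remaining variables.
\end{itemize}
No further generator is needed at a scalar place, because $\det X_v=0$ in $Q$.

Lift these elements to $g_1,\dots,g_c\in\mathfrak a$. The ideal generated by $\fm_Q\mathfrak a$ and the $k_\sigma$ is $\fm_Q$-primary. By prime avoidance we may alter the $g_i$ by elements of $\fm_Q\mathfrak a$ so that, with the $k_\sigma$, they form a system of parameters. By Nakayama's lemma they still generate the kernel above. Then $R=Q/(g_1,\dots,g_c)$ is finite free over $\Lambda$, it surjects onto $A$, and $R/\mathfrak BR=A^\cl$. By \cite[Section 3.3]{BrH},
\[
\omega:=\Hom_\Lambda(R,\Lambda)\simeq\mathfrak D\otimes_QR,\qquad\End_R(\omega)=R .
\]
We fix such an isomorphism.

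\emph{Step 3: the comparison.} By Theorem \ref{thm:vanishing}, a generator of $M^\cl$ lifts to $M$. Let $j:R\to M$ be the resulting map. The composite
\begin{equation}\label{eq:loop}
\omega\simeq\mathfrak D\otimes_QR\twoheadrightarrow\fd A\xrightarrow{\ \Theta\ }M^\vee\xrightarrow{\ j^\vee\ }\omega
\end{equation}
is multiplication by some $g\in R$. Writing $[k]\in\omega$ for the class of $k\in\mathfrak D$, we have $j^\vee\phi=g[k]$.

Consider $\bar\omega=\omega/\fm_\Lambda\omega=\Hom_L(R/\fm_\Lambda R,L)$. Its submodule killed by $\mathfrak B$ is $\Hom_L(A^\cl,L)$. This submodule is generated by $j^\vee\phi$, because $A^\cl$ is Gorenstein and $j^\vee\phi$ is non-zero on its socle. It also contains $[k]$, because $\mathfrak D_\sigma k\subset k_\sigma\mathfrak D$ for each $\sigma$. So $[k]=g'j^\vee\phi$ in $\bar\omega$ for some $g'\in R$. Then $1-gg'$ kills the non-zero element $j^\vee\phi$ of $\bar\omega$, and $g$ must be a unit.

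Thus $j^\vee$ is surjective, so $j$ is a split injection of $\Lambda$-modules. Since $j$ factors through $A$, we get $R=A$. By (2), the cokernel of $j$ has rank zero over $\Lambda$, so it vanishes. Hence $j$ and all the maps in \eqref{eq:loop} are isomorphisms.

It follows that $\fd/\fm\fd=\mathfrak D/\fm_Q\mathfrak D$. To compute this space, embed each determinantal ring in a power series ring by writing the rows of $Y_v$ as independent multiples of a generic form $\eta_v\wedge(\cdot)$. The generator $\prod\nu_\sigma(y_\sigma)$ of $\mathfrak D$ becomes $\prod u_\sigma\cdot\prod(\eta_v\wedge y_\sigma)$. These generators are homogeneous of one degree, so their span maps isomorphically to $\mathfrak D/\fm_Q\mathfrak D$. That span is $\prod u_\sigma\cdot\Pol$.
\end{proof}

\begin{cor}\label{cor:unique}
Every algebraic $\phi'\in\sM^\vee$ has the form $g\phi$, with $g\in\sO(U)$ and $g(x)=\phi'(\Phi)$.
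\end{cor}

\begin{proof}
Since $\sM$ is free of rank one, all endomorphisms of $\sM^\vee$ are scalars. So the map $a\mapsto a\phi'/k$ equals $g\Theta$ for some $g$. Take $a=k$, and then evaluate at $\Phi$.
\end{proof}

Let $\widetilde U$ be the blow-up of $U$ along $\fd$, and put $\sO(1)=\fd\sO_{\widetilde U}$.

\begin{prop}\label{prop:fiber}
The reduced fiber of $\widetilde U$ over $x$ is $\prod_v\mathbf P(E_v)$. Restricting sections of $\sO(1)$ to it gives the isomorphism $\fd/\fm\fd\simeq\Pol$.
\end{prop}

\begin{proof}
The corresponding statements hold for the closed fiber of $\widetilde Z$. Over $A$, the space $\widetilde U$ is the closure of the locus $k\ne0$ in $\widetilde Z\otimes_QA$. So it suffices to show that no component of $\widetilde Z\otimes_QA$ lies over $k=0$.

Every component has dimension at least $d$, because $\widetilde Z\otimes_QA$ is cut out by $c$ equations. Suppose that one lies over $k=0$, with generic fiber of dimension $r$ over its image in $\Spec A$. If $r=0$, its dimension is less than $d$. If $r>0$, then at least $r$ of the matrices $Y_v$ vanish on the image. Since $n_v\ge2$ at scalar places, at least $2r$ of the $k_\sigma$ vanish there, and the dimension is at most $d-2r+r<d$. Both cases are impossible.
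\end{proof}

\section{$p$-adic $L$-functions}\label{sec:L}

\subsection{The eigenclasses}\label{subsec:eigenclasses}
The dual of $H^d_c(Y,\sD_\lambda)^\epsilon[\fm]$ is $\sM^\vee/\fm\sM^\vee$. Theorem \ref{thm:structure} identifies this space with $\Pol$, sending $\phi$ to $\delta$.

By Corollary \ref{cor:unique}, the identification does not depend on $\phi$. It does not depend on $h_\sigma$ either, since scaling $h_\sigma$ changes $\nu_\sigma$ and $\wedge$ by the same factor at $x$.

\begin{defn}
For $\eta\in E$, let $\Psi_\eta\in H^d_c(Y,\sD_\lambda)^\epsilon[\fm]$ be the class that corresponds to evaluation at $\eta$.
\end{defn}

By construction, scaling $\Phi$ or one $\delta_\sigma$ scales $\Psi_\eta$ by the same constant.

\begin{proof}[Proof of Theorem \ref{thm:eigen}]
The first assertion is Theorem \ref{thm:vanishing}. The isomorphism is the dual of the identification just made. The class $I_\lambda(\Psi_\eta)$ lies in the socle $L\Phi$ of $M^\cl$, and $\phi$ takes the value $\delta(\eta)$ on it. So it equals $\delta(\eta)\Phi$.

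The ring $A\simeq M$ is finite free over $\Lambda$, and the socle of $A/\fm_\Lambda A$ is isomorphic to the eigenspace. This gives the Cohen--Macaulay property and the type.

If $\alpha$ is non-critical, then the eigenspace is a line on which $I_\lambda$ is injective. So no place is scalar and $\delta\ne0$. Conversely, these two conditions and \eqref{eq:nonscalar} give $\fd_\sigma A=k_\sigma A$ for all $\sigma$. Then $M/\fm_\Lambda M=M^\cl$ by Proposition \ref{prop:classical}.
\end{proof}

\subsection{Proof of the main theorem}
For each affinoid weight $\Omega'$, Bergdall and Hansen define an $\sO(\Omega')$-linear period map
\[
\mathscr P:H^d_c(Y,\sD_{\Omega'})\to\sO(\Omega'\times\sX),
\]
compatible with change of weight \cite[Section 7]{BH}. We define
\[
L_p^\epsilon(\pi,\eta)=\mathscr P(\Psi_\eta).
\]
The restriction of $\mathscr P$ to $\sM$ is an element of $\sM^\vee\widehat\otimes\sO(\sX)$. Applying $\Theta^{-1}$ gives an element of $\fd\,\widehat\otimes\,\sO(\sX)$, and hence a section $\mathbf L$ of $\sO(1)$. We let $\boldsymbol\delta$ be the section given by $k\in\fd$.

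For $\chi=\theta\chi_{\rm cycl}^m$ of sign $\epsilon$, let $\phi_\chi\in\sM^\vee$ be the functional $\Psi\mapsto\mathscr P(\Psi)(\chi)$. We need two facts about it.
\begin{itemize}
\item At a cohomological weight $\lambda'$ for which $m$ is critical, $\phi_\chi$ factors through $I_{\lambda'}$. This follows from \cite[Theorem 7.6.4]{BH}, since the $U_v$ are invertible on $\sM$.
\item If $m$ is critical for $\lambda$, the induced form on $M^\cl$ takes the value $\Lambda_\alpha(\theta,m)$ on $\Phi$. This is the calculation in \cite[Corollary 7.6.7 and Proposition 8.2.6]{BH}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The function of \cite{BH} is the period of a non-zero eigenclass, which is chosen to lift $\Phi$ in the non-critical case. So part a follows from Section \ref{subsec:eigenclasses}. Parts b and c hold for the period of any eigenclass \cite[Propositions 7.3.3 and 7.4.2]{BH}.

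Part e(i) follows from Proposition \ref{prop:fiber}. Let $y\in\widetilde U$ lie over $x'\in U$. The surjection $\sM^\vee\to\sO(1)|_y$ is evaluation at a non-zero eigenclass for $x'$, and $\mathbf L(y)$ is the period of this class. This proves e(ii).

If $m$ is critical, then $\phi_\chi$ is algebraic. By Corollary \ref{cor:unique}, we have $\phi_\chi=g_\chi\phi$ with $g_\chi\in\sO(U)$ and $g_\chi(x)=\Lambda_\alpha(\theta,m)$. Thus $\mathbf L(\chi)=g_\chi\boldsymbol\delta$. This proves e(iii), and restriction to the fiber gives d(i).

Now assume only that $|2m-w|\le\kappa_\sigma$. Then $m$ becomes critical once the other weights are large, so $\phi_\chi$ is $\sigma$-algebraic. By Lemma \ref{lem:divide},
\[
\fd_\sigma\cdot\Theta^{-1}(\phi_\chi)\subset k_\sigma\fd .
\]
Near a point of the fiber of $\widetilde U$ over $x$, the ideal $\fd_\sigma$ is generated by a non-zero-divisor $u_\sigma$, and $k_\sigma=u_\sigma\cdot(\eta_v\wedge h_\sigma)$. So $\mathbf L(\chi)$ is divisible by $\eta_v\wedge h_\sigma$. This proves d(ii).

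Finally, let $\mathbf L'$ be as in part f. Under Leopoldt's conjecture, the theorem of Amice--V\'elu and Vi\v sik shows that b, c and d(i) determine the $p$-adic $L$-function at a classical point of small slope. These points are Zariski dense. Hence $\mathbf L(\chi)\mathbf L'=\mathbf L'(\chi)\mathbf L$ for every $\chi$. Choose a critical $\chi$ with $\Lambda_\alpha(\theta,m)\ne0$, divide by the non-zero-divisor $\boldsymbol\delta$, and restrict to the fiber over $x$. By e(iii), we obtain $\mathbf L'=\mathbf L$ there.
\end{proof}

\appendix
\section{Adjoint Selmer groups of CM forms}\label{app}

We prove Theorem \ref{thm:selmer}. By \cite[Theorem B]{NT}, we may assume that $\rho$ is induced from a quadratic CM extension $F'/F$. Then $\ad^0\rho|_{G_{F'}}=1\oplus\psi\oplus\psi^{-1}$, where $\psi$ has infinite order and weight zero.

Restriction to a finite extension is injective on $H^1$. After a solvable totally real base change, we may therefore assume that $d$ is even and that $\pi$ is unramified at all finite places. The finiteness of the class group gives $H^1_f(F,L)=0$. The Euler characteristic formula for Selmer groups \cite{FPR} gives
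\[
\dim H^1_f(F,\ad^0\rho)=\dim H^1_f(F,\ad^0\rho(1)),
\]
since the terms at $p$ and at infinity both equal $d$. We show that the right side is zero.

\subsection{Auxiliary primes}
Let $\mathcal O\subset L$ be the ring of integers. Let $R=\rho(\mathcal O[G_F])$, which is an order in $M_2(L)$, and let $R^*=\Hom(R,\mathcal O)$. Fix a sufficiently small level, maximal outside an ideal $\mathfrak r$ prime to $p$.

Let $s$ be a cocycle with class in $H^1_f(F,\ad^0\rho(1))$. For reasons of weight, the local groups $H^1_f$ vanish at $\mathfrak r$. After scaling, we may thus assume that $s$ takes values in $R(1)$, is unramified outside $p\mathfrak r$, and is locally trivial at $\mathfrak r\infty$.

Let $F_\infty$ be the field cut out by $\rho$ and $\chi_{\rm cycl}$. Fix a complex conjugation $c$ and an element $\tau\in G_{F_\infty}$. For each $n$, choose a prime $\fq$ whose Frobenius $\phi$ agrees with $c\tau$ modulo $p^n$ under $\rho$, $\chi_{\rm cycl}$ and $s$. Write $q$ for its norm. Modulo $p^n$ we have $q\equiv-1$, and $T_\fq,S_\fq$ act on $\pi$ as $0,1$. Below, $O(1)$ denotes a quantity bounded independently of $n$.

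\subsection{A Shimura curve}
Consider the Shimura curve of our fixed level for the quaternion algebra ramified at $\fq$ and at all infinite places but one. Let $H$ be its first \'etale cohomology, with coefficients in a lattice of $\sL_\lambda$, modulo torsion.

By \cite{Car}, with a suitable normalization of the Galois action, $H\otimes\overline{\Q}_p$ is a sum of representations $\rho_{\pi'}$. Each $\pi'$ has weight $\lambda$, is unramified at $p$, and is an unramified special representation at $\fq$. Let $\gamma$ generate the pro-$p$ tame inertia at $\fq$, and put $N=\gamma-1$. Then $N$ has rank one on each $\rho_{\pi'}$. Let $U$ be the Hecke operator of a uniformizer of the division algebra at $\fq$. Then
\[
U^2=S_\fq,\qquad\phi N=UN,\qquad N\phi=qUN .
\]

Put $H_0=\ker N$ and $C=H_0/NH$. We recall the description of $C$ given by the \v Cerednik--Drinfeld uniformization and the Picard--Lefschetz formula \cite{Raj}. Let $\mathcal S$ be the lattice of forms of weight $\lambda$, and of our fixed level, on the definite quaternion algebra split at all finite places. It does not depend on $\fq$. Let $\mathcal S_\fq$ be the lattice with additional Iwahori level at $\fq$. The degeneracy maps and their traces give
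\[
\mathcal S^2\xrightarrow{\ \partial^*\ }\mathcal S_\fq\xrightarrow{\ \partial\ }\mathcal S^2 .
\]
Then $H_0$ is $\coker\partial^*$ modulo torsion, and $NH$ is the image of $\ker\partial$. So $C$ is the quotient of $\im\partial/\im\partial\partial^*$ by the image of the torsion of $\coker\partial^*$. Up to units, the entries of $\partial\partial^*$ are $q+1$ and $T_\fq$.

A form with coefficients in $L/\mathcal O$ that is killed by $\partial^*$ is invariant under $\mathrm{SL}_2(F_\fq)$. By strong approximation it is killed by $t_v$, for any fixed good place $v$. The same holds in the dual weight. Thus $t_v$ kills both the torsion of $\coker\partial^*$ and $\coker\partial$.

Let $\fp_0$ be the ideal of $\pi$ in the Hecke algebra generated by $S_\fq$ and the operators away from $p\mathfrak r\fq$. A surjection $\mathcal S\to\mathcal O$ with the eigenvalues of $\pi$ induces a surjection $\coker\partial\partial^*\to\mathcal O/p^n$. By the previous paragraph, $C/(\fp_0,p^n)C$ has exponent at least $p^{n-O(1)}$.

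The eigenvalue of $S_\fq$ on $\pi$ has square roots $\pm u$, congruent to $\pm1$ modulo $p^{n-1}$, and $(U-u)(U+u)\in\fp_0$. We can therefore choose the sign of $u$ so that the same bound holds after dividing further by $U-u$.

Let $\mathbf T\subset\mathcal O\times\End(H)$ be the $\mathcal O$-algebra generated by $(u,U)$, which we again call $U$, and by the Hecke operators above. These act on the first factor through $\pi$. Let $\fp=\ker(\mathbf T\to\mathcal O)$ and $I=(\fp,p^n)$. Call $t\in\mathbf T$ \emph{admissible} if its image in $\mathcal O$ has valuation $O(1)$. We have shown:
\begin{equation}\label{eq:raise}
H_0/IH_0\text{ has exponent at least }p^{n-O(1)}.
\end{equation}
On the other hand, a fixed Hecke operator $t_1\notin\fp_0$ maps $\mathcal S$ into its $\pi$-eigenspace. So $t_1\fp_0$ kills $C$. With the admissible element $t=t_1(U+u)$, we get
\begin{equation}\label{eq:lower}
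t\,\fp H_0\subset NH .
\end{equation}

\subsection{The monodromy ideal}
Let $\mathcal A$ be the image of $\mathbf T[G_F]$ in $R\times\End(H)$. By Chebotarev's theorem, the traces of $\rho$ and the $\rho_{\pi'}$ define a map $\tr:\mathcal A\to\mathbf T$. Fix $g_1,\dots,g_4\in G_F$ whose images form a basis of $M_2(L)$. Then $\Delta=\det(\tr(g_ig_j))$ is admissible. Cramer's rule gives
\begin{equation}\label{eq:cramer}
\Delta a\in\sum_{i,j}\mathbf T\cdot\tr(ag_i)\,g_j\qquad(a\in\mathcal A).
\end{equation}
Since $\rho$ is unramified at $\fq$, the ideal $\mathfrak y=\tr(N\mathcal A)$ is contained in $\fp$.

\begin{lem}\label{lem:mono}
The image of $\mathfrak y$ in $\fp/I\fp$ has exponent at least $p^{n-O(1)}$.
\end{lem}

\begin{proof}
Suppose that $p^a\mathfrak y\subset I\fp$. By \eqref{eq:cramer}, we have $p^a\Delta NH\subset I\fp H$. The operator $e=\phi-qU$ maps $H$ into $H_0$, and acts on $H_0$ as the admissible element $(1-q)U$. Applying $e$ and then \eqref{eq:lower}, we find that $p^{a+O(1)}$ kills $NH/INH\simeq(H/H_0)\otimes\mathbf T/I$.

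The operator $e'=\phi-U$ kills $H_0$. For $g,g'\in G_F$, the endomorphism $eg'e'g$ of $H_0$ therefore factors through $H/H_0$. It is multiplication by $\tr(eg'e'g)$. The image of this element in $\mathcal O$ is congruent to $\tr\rho\bigl((c\pm1)g'(c\mp1)g\bigr)$ modulo $p^{n-1}$, so it is admissible for suitable fixed $g,g'$. Hence $p^{a+O(1)}$ kills $H_0/IH_0$, and \eqref{eq:raise} gives $a\ge n-O(1)$.
\end{proof}

\subsection{Reciprocity}
By Lemma \ref{lem:mono}, there is a linear map $\mu:\fp/I\fp\to\mathcal O/p^n$ such that $\mu(\mathfrak y)$ contains $p^{O(1)}$. Let $J=\ker(\mathcal A\to R)$. By \eqref{eq:cramer}, we have $\Delta\tr(J^2)\subset\fp^2$. So the formula
\[
\beta(y)(a)=\mu(\Delta\tr(ya))
\]
defines a map of bimodules $\beta:J/J^2\to R^*/p^n$.

The obstruction to extending $\beta$ to a derivation of $\mathcal A$ lies in the Hochschild cohomology group $HH^2(R,R^*/p^n)$. Since $R\otimes L$ is separable, this group is killed by a power $p^b$ that depends only on $R$. Let $D$ be a derivation extending $p^b\beta$. Then $z_n(g)=D(g)g^{-1}$ is a cocycle $G_F\to R^*/p^n$, unramified outside $p\mathfrak r\fq$. Its value $y_n=z_n(\gamma)=p^b\beta(N)$ has valuation $O(1)$, and
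\[
y_n(a\phi)=u\,y_n(a),\qquad y_n(\phi a)=qu\,y_n(a).
\]

Pass to a subsequence along which $y_n$, $u$, and the restrictions of $z_n$ to the $G_{F_v}$ for $v\mid p$ all converge. The limit of $y_n$ has the form $\tr(y\,\cdot\,)$, where $y\ne0$ and $\rho(c)y=\pm y=-y\rho(c)$. So $y$ spans one of two nilpotent lines $\mathfrak n_\pm$ that depend only on $\rho(c)$.

The extension of $R/p^n$ by $R^*/p^n$ defined by $D$ is a finite $\mathcal A$-module. It is therefore a quotient of a lattice in a crystalline representation, with Hodge--Tate weights in a fixed interval. Liu's theorem \cite{Liu} says that a lattice is crystalline if all its finite quotients have this property. So for $v\mid p$ the limit of the $z_n$ lies in $H^1_f(F_v,\ad\rho)$, and the local pairings $\langle z_n,s\rangle_v$ tend to zero.

The local pairings vanish at all other places except $\fq$. At $\fq$ the pairing is $y_n(s(\phi))$, up to a unit. Global reciprocity now shows that $s(c\tau)=s(c)+c\,s(\tau)$ is orthogonal to $\mathfrak n_+$ or to $\mathfrak n_-$.

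This holds for every $\tau\in G_{F_\infty}$. The group $s(G_{F_\infty})$ is Zariski dense in its span $W$, which is a subrepresentation of $\ad^0\rho(1)$. Hence $W$ is orthogonal to one of the lines $\mathfrak n_\pm$. In a basis where $G_{F'}$ acts diagonally and $\rho(c)=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, these lines are spanned by $\left(\begin{smallmatrix}1&\mp1\\\pm1&-1\end{smallmatrix}\right)$. Each of them generates $\ad^0\rho$, so $W=0$.

Thus $s$ is inflated from $\mathrm{Gal}(F_\infty/F)$. The open subgroup fixing $F'$ is abelian, and it acts on $\ad^0\rho(1)$ through three non-trivial characters. So $H^1(F_\infty/F,\ad^0\rho(1))=0$, and the class of $s$ is zero. This proves Theorem \ref{thm:selmer}.

\end{document}
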